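# A Tsen theorem for varieties with positive tangent bundle

Claude

*Autonomous unpublished manuscript*

### Abstract

We show that a projective variety over the function field of a curve over an algebraically closed field of positive characteristic has a rational point if its tangent bundle is ample on one curve, of any genus. This answers the question of Lang and Manin over such fields for Fano varieties with semistable tangent bundle.

## 1. Introduction

Let $k$ be an algebraically closed field of characteristic $p>0$, and let $K$ be the function field of a smooth projective curve $B$ over $k$. Varieties are geometrically integral and of positive dimension. Tsen's theorem says that $K$ is quasi-algebraically closed [Lan52].

THEOREM 1. *A hypersurface of degree $d\leqslant n$ in $\mathbb P^n_K$ has a $K$-rational point.*

For a smooth hypersurface, the inequality $d\leqslant n$ means that the anticanonical class is ample. An intrinsic version of the theorem is therefore expected. The following question goes back to Lang and Manin; see [Kol96, Section IV.6].

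QUESTION 2. *Does every smooth Fano variety over $K$ have a $K$-rational point?*

The corresponding statement in characteristic zero follows from [Cam92, KMM92b] and the theorem of Graber, Harris, and Starr [GHS03]. Over finite fields it was proved by Esnault [Esn03]. Over $K$, de Jong and Starr found rational points on all separably rationally connected varieties [dJS03]. Their theorem requires a *rational* curve on which the tangent bundle is ample. Such curves are hard to produce in characteristic $p$, and Waldron and Witaszek recently constructed a smooth Fano fourfold which has none [WW].

We remove the restriction on the genus. An *ample curve* on a variety $X$ over an algebraically closed field is a morphism
$$f:C\longrightarrow X^{\mathrm{sm}}$$
from a smooth projective connected curve to the smooth locus of $X$, such that $f^*T_X$ is ample.

THEOREM 3. *Let $X$ be a projective variety over $K$. If $X_{\overline K}$ has an ample curve, then $X$ has a $K$-rational point.*

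In characteristic zero, a smooth projective variety with an ample curve is rationally connected [BM16, KST07]. Gounelas began the study of such varieties in positive characteristic [Gou16]. To our knowledge, it is not known whether they are separably rationally connected, and our proof does not decide this.

Unlike the hypothesis of de Jong and Starr, that of Theorem 3 can be deduced from slopes alone.

THEOREM 4. *Let $X$ be a smooth projective variety over $K$, and let $H$ be an ample divisor on $X_{\overline K}$. If every nonzero subsheaf of the cotangent bundle of $X_{\overline K}$ has negative $H$-degree, then $X_{\overline K}$ has an ample curve, and $X$ has a $K$-rational point.*

Thus Question 2 has a positive answer, in every dimension and every positive characteristic, in each of the following cases:

(i) the tangent bundle of $X_{\overline K}$ is semistable for some polarization;

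(ii) the Picard group of $X_{\overline K}$ is generated by an ample class $H$, and $H^0(X_{\overline K},\Omega^q(-jH))=0$ for all $q\geqslant1$ and $j\geqslant 0$.

Stability of the tangent bundle was related to separable rational connectedness by Tian, for Fano varieties of Picard number one which already have a free rational curve [Tia15]. Starr, Tian, and Zong developed this method for complete intersections whose degrees are smaller than the characteristic [STZ22]. No rational curves are used in the present paper.

We do not settle Question 2 in general. What Theorem 4 shows is that the cotangent bundle of a counterexample must have, for every polarization, a nonzero subsheaf of nonnegative degree. The fourfold of [WW] has such a subsheaf, so some Fano varieties remain outside the scope of our results.

Two ideas in the proof of Theorem 3 are borrowed. As in [dJS03], we move a curve in a linear system on a surface until it acquires a section as a component. As in the smoothing of combs of Kollár, Miyaoka, and Mori [KMM92a], we attach many vertical curves while keeping the obstruction space bounded. Here the vertical curves have large genus, and we compensate for this with a nonreduced handle. We never remove the obstruction. The curves which map to $X$ form a subvariety of bounded codimension in a large projective space, and an intersection argument finds the section. Theorem 4 then follows from an asymptotic restriction theorem for strongly semistable sheaves (Proposition 10).

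## 2. Sections

We use two standard facts about a flat projective family of curves $\mathscr C\to S$. First, ampleness of a vector bundle on a fiber is an open condition. Second, let $Z\subseteq\mathscr C$ be finite and flat over $S$, and fix a morphism from $Z$ to a smooth variety $U$. The scheme of morphisms from the fibers to $U$ which extend the given one is smooth over $S$ at $f:\mathscr C_s\to U$ if
$$H^1(\mathscr C_s,\,f^*T_U\otimes I_{Z_s})=0.$$
See [Kol96, Theorem II.1.7].

### 2.1 Ample curves

In this subsection $X$ is a variety over an algebraically closed field of characteristic $p$. For an integer $N\geqslant0$, we say that $f:C\to X^{\mathrm{sm}}$ is *$N$-ample* if $f^*T_X(-Nc)$ is ample for one, and hence for every, point $c\in C$. The composition of an $N$-ample curve with a finite covering of $C$ is again $N$-ample.

LEMMA 5. *Let $f:C\to X^{\mathrm{sm}}$ be an ample curve of genus $g$.*

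(i) *If $f$ is $N$-ample and $Z$ is a divisor of degree at most $N-2g+2$, then $H^1(C,f^*T_X(-Z))=0$.*

(ii) *For any $N$, the composition of $f$ with the Frobenius morphism $C'\to C$ of sufficiently large degree $p^e$ is $N$-ample.*

*Proof.* By Serre duality, a nonzero class in (i) gives a nonzero map $f^*T_X\to\omega_C(Z)$. Its image is a line bundle of degree at most $N$. But every line bundle quotient of $f^*T_X$ has degree greater than $N$.

For (ii), choose a rational number $\epsilon>0$ such that the $\mathbb Q$-twist of $f^*T_X$ by $-\epsilon c$ is ample. Its pullback to $C'$ is ample, and it is enough to take $\epsilon p^e\geqslant N$. □

Note that $C'$ has the same genus as $C$.

PROPOSITION 6. *Suppose that $X$ has an ample curve. There is a dense open subset $X^\circ\subseteq X^{\mathrm{sm}}$ with the following property. For any points $x_1,\ldots,x_d\in X^\circ$, not necessarily distinct, there are an ample curve $f:C\to X^{\mathrm{sm}}$ of genus at least $2$ and distinct points $c_i\in C$ with $f(c_i)=x_i$.*

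*Proof.* Start with any ample curve. After a finite covering, its genus is at least $2$. Mark $d$ distinct points on it. By Lemma 5, after composing with Frobenius, the evaluation map
$$\operatorname{Hom}(C,X^{\mathrm{sm}})\longrightarrow X^d$$
is smooth at the given curve. Hence a general $d$-tuple of points of $X$ lies on an ample curve. Let $X^\circ$ be the open set obtained for $d=1$. The same argument, applied to morphisms with one prescribed value, shows that any point of $X^\circ$ is joined to a general point of $X$ by an ample curve.

Choose a general $d$-tuple $(y_1,\ldots,y_d)$. We obtain an ample curve $C_0$ with $d$ marked points mapping to $y_1,\ldots,y_d$, and ample curves $C_1,\ldots,C_d$, where $C_i$ has two marked points mapping to $x_i$ and $y_i$. By Lemma 5, we may assume that on each of these curves the pullback of $T_X$, twisted down by all the marked points, has no $H^1$.

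Glue $C_i$ to $C_0$ at the marked points over $y_i$. This gives a nodal curve $C$ with $d$ remaining marked points $c_i$, and a morphism $f:C\to X^{\mathrm{sm}}$ such that $f^*T_X$ is ample. The subsheaf of $f^*T_X(-\sum c_i)$ consisting of sections vanishing at the nodes has no $H^1$, and the quotient has finite support. Therefore
$$H^1\Big(C,f^*T_X\big(-\textstyle\sum c_i\big)\Big)=0.$$
It follows that $f$ deforms along a smoothing of $(C,c_1,\ldots,c_d)$, with the values $x_i$ kept fixed. A general such deformation has the required properties. □

### 2.2 Construction

Let $X$ be as in Theorem 3. Until the end of Section 2.4, we assume that $k$ is uncountable. We construct a curve over $K$ which has a rational point and maps to $X$ over $\overline K$. The map will be defined over $K$ on a thick point of large degree.

PROPOSITION 7. *There are a smooth projective geometrically connected curve $D$ over $K$, a point $\sigma\in D(K)$, a closed point $P\neq\sigma$, and a multiple $Z=rP$, together with morphisms*
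$$z:Z\longrightarrow X\quad\text{over }K,\qquad h:D_{\overline K}\longrightarrow X^{\mathrm{sm}}_{\overline K}\quad\text{over }\overline K,$$
*such that*

(i) *$\deg Z\geqslant 2g(D)+1$,*

(ii) *$h$ restricts to $z$ on $Z_{\overline K}$, and*

(iii) *$H^1(D_{\overline K},h^*T_X(-Z))=0$.*

*Proof.* After shrinking, we may assume that the open set $X^\circ$ of Proposition 6 is defined over $K$. Being smooth, it has a point $x$ over a finite Galois extension $L/K$, which we may take to have degree $d\geqslant2$. Let $\tau_1,\ldots,\tau_d$ be the embeddings of $L$ in $\overline K$, and put $x_i=\tau_i(x)$. Proposition 6 gives an ample curve through the points $x_i$, of some genus $g\geqslant 2$.

For $N\geqslant1$, let $O_N$ be the set of pointed curves $(C,c_1,\ldots,c_d)\in\mathscr M_{g,d}(\overline K)$ which admit a morphism $f_N:C\to X^{\mathrm{sm}}_{\overline K}$ such that

- $f_N$ is $(dN+2g)$-ample, and
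- $f_N$ is constant with value $x_i$ on the subscheme $Nc_i$, for each $i$.

Composing the given curve with a Frobenius morphism of large degree shows that $O_N$ is nonempty. By Lemma 5, the bundle $f_N^*T_X(-\sum Nc_i)$ has no $H^1$, so $O_N$ is open.

The stack $\mathscr M_{g,d}$ is geometrically irreducible [DM69]. Its $k$-points outside $O_N$ therefore lie in a proper closed substack defined over $k$. Since $k$ is uncountable, there is a pointed curve $(C,c_1,\ldots,c_d)$ over $k$ which belongs to every $O_N$. We fix such a curve.

Let $V$ be the Weil restriction of $C_L$ from $L$ to $K$. This is a smooth projective $K$-variety with $V_{\overline K}\simeq C_{\overline K}^{\,d}$. Write
$$\operatorname{pr}:V_{\overline K}\longrightarrow C_{\overline K}$$
for the projection indexed by $\tau_1$. A $K$-morphism $\operatorname{Spec}L\to V$ is the same as an $L$-morphism
$$\operatorname{Spec}(L\otimes_KL)\longrightarrow C_L.$$
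The source consists of $d$ copies of $\operatorname{Spec}L$, and we send them to the points $c_i$. This defines a closed point $P\in V$ with residue field $L$. With the appropriate numbering, its geometric point $P_i$ corresponding to $\tau_i$ satisfies
$$\operatorname{pr}(P_i)=c_i.$$

Choose any $\sigma\in V(K)=C(L)$. Since $K$ is infinite and $P$ is separable, Bertini's theorem gives a smooth geometrically connected curve $D\subseteq V$ through $P$ and $\sigma$, cut out by hypersurfaces of large degree [KA79]. The restriction $\varphi:D_{\overline K}\to C_{\overline K}$ of $\operatorname{pr}$ is finite, because $c_1\neq c_2$.

Choose $r$ with $rd\geqslant2g(D)+1$, and put $Z=rP$. Since $L/K$ is separable, there is a retraction $Z\to P$ over $K$. Let $z$ be its composition with $x:P\to X$. Over $\overline K$, the morphism $z$ is constant with value $x_i$ on $rP_i$.

Finally, choose $N\geqslant r$ with $dN\geqslant rd+2g(D)$, and put $h=f_N\circ\varphi$. Since $\varphi$ maps $rP_i$ into $Nc_i$, we have (ii). Since $h$ is $(dN+2g)$-ample, Lemma 5 gives (iii). □

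Embed $X$ in $\mathbb P^n_K$, and let $\mathscr X\subseteq B\times\mathbb P^n$ be its closure. Lifting the affine coordinates of $z$ to $\mathscr O_{D,P}$, we extend $z$ to a $K$-morphism $D\to\mathbb P^n_K$. Choose a smooth projective surface
$$\pi:W\longrightarrow B$$
with generic fiber $D$, such that this morphism extends to $W\to B\times\mathbb P^n$.

Let $\Sigma$ and $G$ be the scheme-theoretic closures of $\sigma$ and $Z$ in $W$. Both are Cartier divisors, and $\Sigma$ is a section of $\pi$. Since $Z$ maps into $X$, we obtain a $B$-morphism
$$\gamma:G\longrightarrow\mathscr X.$$

The morphism $h$ is defined over a finite extension of $K$, and we spread it out over an open subset of the corresponding curve. It follows that, for all but finitely many $b\in B(k)$, the fiber $W_b$ is smooth and there is a morphism $h_b:W_b\to\mathscr X_b$ such that

(a) the image of $h_b$ lies in the smooth locus of $\mathscr X\to B$,

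(b) $h_b$ and $\gamma$ agree on the scheme $G\cap W_b$, and

(c) $H^1\big(W_b,\,h_b^*T_{\mathscr X/B}(-G\cap W_b)\big)=0$.

### 2.3 Deformations

Choose $m$ distinct points $b_1,\ldots,b_m$ as above, and consider the divisor
$$C_m:=G+W_{b_1}+\cdots+W_{b_m}.$$
It is the scheme-theoretic union of $G$ and the $m$ fibers. By (b), the morphisms $\gamma$ and $h_{b_j}$ glue to a $B$-morphism
$$f:C_m\longrightarrow\mathscr X.$$
Let $\Lambda=|C_m|$ be the complete linear system, and let $\mathscr C\subseteq W\times\Lambda$ be the universal divisor. Let $\mathscr H\to\Lambda$ be the scheme, locally of finite type, which parametrizes $B$-morphisms from the fibers of $\mathscr C\to\Lambda$ to $\mathscr X$.

Write $\mathbf L$ for the cotangent complex of $\mathscr X$ over $B$, and set
$$\nu:=\dim_k\operatorname{Ext}^1_G(\gamma^*\mathbf L,\mathscr O_G).$$
Pullbacks of $\mathbf L$ are derived. The number $\nu$ is finite, because $G$ is projective and $\mathbf L$ is bounded above with coherent cohomology. It does not depend on $m$.

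PROPOSITION 8. *There is an irreducible component of $\mathscr H$ whose image in $\Lambda$ has closure of codimension at most $\nu$.*

*Proof.* Apply $\operatorname{Ext}(f^*\mathbf L,-)$ to the exact sequence
$$0\longrightarrow\bigoplus_{j=1}^m\mathscr O_{W_{b_j}}(-G\cap W_{b_j})\longrightarrow\mathscr O_{C_m}\longrightarrow\mathscr O_G\longrightarrow0.$$
By (a), the group $\operatorname{Ext}^1$ of the first term is the direct sum of the groups in (c), and hence vanishes. Therefore
$$\dim\operatorname{Ext}^1(f^*\mathbf L,\mathscr O_{C_m})\leqslant\nu.$$

Consider a small extension of Artinian local rings with kernel $J$, together with a deformation of $C_m$ in $\Lambda$ over the larger ring. Since $\mathscr C$ is flat over $\Lambda$, this gives a square-zero extension of $B$-schemes with ideal $\mathscr O_{C_m}\otimes J$. By [Ill71, Section III.2.2], the obstruction to extending a deformation of $f$ across it lies in
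$$\operatorname{Ext}^1(f^*\mathbf L,\mathscr O_{C_m})\otimes J.$$
Thus $\mathscr H\to\Lambda$ has an obstruction space of dimension at most $\nu$ at $f$.

Let $a$ be the dimension of the tangent space at $f$ to the fiber of $\mathscr H\to\Lambda$. The usual bound on the number of relations by the dimension of an obstruction space [Kol96, Section I.2] gives a presentation
$$\widehat{\mathscr O}_{\mathscr H,f}\simeq\widehat{\mathscr O}_{\Lambda,C_m}[[u_1,\ldots,u_a]]/(g_1,\ldots,g_\nu).$$
Any component of $\mathscr H$ through $f$ therefore has dimension at least $\dim\Lambda+a-\nu$. Its fiber over $C_m$ has dimension at most $a$ at $f$. Hence its image has dimension at least $\dim\Lambda-\nu$. □

### 2.4 Proof of Theorem 3

The scheme of sections of a projective model of $X$ over $B$ is locally of finite type over $k$. If it has a point over an extension of $k$, then it has a $k$-point. Thus there was no loss in assuming that $k$ is uncountable.

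Let $\Lambda'\subseteq\Lambda$ be the irreducible closed subset given by Proposition 8. For $j=1,2$, let $\Lambda_j\subseteq\Lambda$ be the linear subspace of divisors containing $j\Sigma$. It is the projectivization of
$$H^0\big(B,\ \mathscr E_j(b_1+\cdots+b_m)\big),\qquad\mathscr E_j:=\pi_*\mathscr O_W(G-j\Sigma).$$
By Proposition 7(i) and the Riemann-Roch theorem on $D$, the vector bundle $\mathscr E_j$ has rank $\deg Z-j+1-g(D)$. The two ranks differ by one. Hence the Riemann-Roch theorem on $B$ gives
$$\dim\Lambda_1-\dim\Lambda_2=m+\text{constant}$$
for all large $m$, where the empty set has dimension $-1$. Choose $m$ so that this difference exceeds $\nu$. Since $\Lambda$ is a projective space,
$$\dim(\Lambda'\cap\Lambda_1)\geqslant\dim\Lambda_1-\nu>\dim\Lambda_2.$$
Therefore some divisor $\lambda\in\Lambda'$ contains $\Sigma$ with multiplicity exactly one.

Choose a smooth pointed curve $(T,0)$ and a morphism $T\to\Lambda'$ which sends $0$ to $\lambda$ and lifts to $\mathscr H$ at the generic point of $T$. Let $\mathscr C_T\to T$ be the induced family of divisors. Its generic fiber has a $B$-morphism to $\mathscr X$.

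Let $R$ be the local ring of $\mathscr C_T$ at the generic point of $\Sigma\times\{0\}$. The family is flat, and its special fiber is reduced at that point. Hence $R$ is a discrete valuation ring, with residue field $k(\Sigma)=K$. Its generic point lies in the generic fiber of $\mathscr C_T\to T$, so it maps to $\mathscr X$ over $B$. Since $\mathscr X$ is proper over $B$, this map extends to $\operatorname{Spec}R$. Its restriction to the closed point is a $K$-rational point of $X$. □

Kollár's argument for separably rationally connected varieties [Deb03] now applies without change.

COROLLARY 9. *Let $X$ be a smooth projective variety over $k$ with an ample curve. Then every automorphism of $X$ of prime order has a fixed point, and the étale fundamental group of $X$ is trivial.*

*Proof.* Let $\ell$ be the order of the automorphism. Choose a cyclic covering $B'\to\mathbb P^1$ of degree $\ell$, of Kummer or Artin-Schreier type, which is totally ramified at a point $b'$. By Theorem 3, the twist of $X$ by this covering has a rational point. This is an equivariant morphism $B'\to X$, and the image of $b'$ is a fixed point.

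A connected finite étale Galois covering of $X$ has an ample curve, obtained by pullback. Its Galois group acts freely, so it has no element of prime order. □

## 3. Slopes

Let $Y$ be a smooth projective variety of dimension $m$ over an algebraically closed field of characteristic $p$, and let $H$ be a very ample divisor. For a torsion-free sheaf $E$ of rank $r$, write
$$\mu(E)=\frac{c_1(E)\cdot H^{m-1}}{r},\qquad\Delta(E)=2rc_2(E)-(r-1)c_1(E)^2.$$
Let $F$ be the absolute Frobenius morphism. The sheaf $E$ is *strongly semistable* if $F^{e*}E$ is semistable for all $e\geqslant0$. We use the following results.

1. For large $e$, the Harder-Narasimhan factors of $F^{e*}E$ are strongly semistable [Lan04, Theorem 2.7]. Their slopes, divided by $p^e$, will be called the *strong slopes* of $E$.

2. The reflexive exterior powers of a strongly semistable sheaf are semistable [RR84], [Lan04, Theorem 6.1].

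3. Let $D_1,\ldots,D_{n-1}$ be nef divisors on a smooth projective variety of dimension $n$, with numerically nontrivial product. If a torsion-free sheaf $E$ is strongly semistable for the slope defined by $D_1\cdots D_{n-1}$, then $\Delta(E)\cdot D_2\cdots D_{n-1}\geqslant0$ [Lan04, Theorem 3.2].

4. If no subsheaf of $\Omega_Y$ has positive slope, then every semistable sheaf on $Y$ is strongly semistable [MR83, Theorem 2.1].

### 3.1 Restriction

The proof of the next proposition follows Langer's method of combining Bogomolov's inequality with the Hodge index theorem [Lan04, Lan10]. We apply it on the full incidence variety.

PROPOSITION 10. *Suppose that $m\geqslant2$. Let $E$ be a strongly semistable torsion-free sheaf of rank $r$ on $Y$, and let $Y_a$ be the geometric generic hypersurface section of degree $a$. Then every strong slope of $E|_{Y_a}$ has the form $a(\mu(E)+\alpha)$, where*
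$$\alpha^2\leqslant\frac{H^m\,\big(\Delta(E)\cdot H^{m-2}\big)}{r(2a-1)}.$$

*Proof.* Embed $Y$ in $\mathbb P^n$ by $H$. Let $U$ be the space of forms of degree $a$ on $\mathbb P^n$, and let $\mathbb P^N$ be the space of lines in $U$. The incidence variety
$$I\subseteq Y\times\mathbb P^N$$
is a divisor of class $aH+\eta$, where $\eta$ is the hyperplane class of $\mathbb P^N$. The projection $\rho:I\to Y$ is the bundle of lines in
$$\mathscr K:=\ker\big(U\otimes\mathscr O_Y\longrightarrow\mathscr O_Y(aH)\big).$$
Since the ideal of a point is generated by linear forms, $\mathscr K$ is a quotient of a sum of copies of $\Omega_{\mathbb P^n}(1)|_Y$. Hence $\mathscr K(H)$ is globally generated. It follows that, for $b\geqslant0$, the bundle
$$\rho_*\mathscr O_I(b\eta)=\operatorname{Sym}^b(\mathscr K^\vee)$$
embeds in a sum of copies of $\mathscr O_Y(bH)$.

Choose $q=p^e$ so that the Harder-Narasimhan factors of $F^{e*}E|_{Y_a}$ are strongly semistable. The filtration is defined on the generic fiber of $I\to\mathbb P^N$, and we extend it to a filtration by saturated subsheaves
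$$0=S_0\subset S_1\subset\cdots\subset S_t=\rho^*F^{e*}E.$$
Let $Q_i=S_i/S_{i-1}$, let $r_i$ be its rank, and write
$$\frac{c_1(Q_i)}{q\,r_i}-\frac{c_1(E)}{r}=A_i-\beta_i\eta,\qquad A_i\in\operatorname{Pic}(Y)_{\mathbb Q},\quad\beta_i\in\mathbb Q.$$
Put $\alpha_i=A_i\cdot H^{m-1}$. The strong slopes of $E|_{Y_a}$ are the numbers $a(\mu(E)+\alpha_i)$, and $\alpha_1>\cdots>\alpha_t$.

We first claim that, for every $j$,
$$\sum_{i\leqslant j}r_i\alpha_i\ \leqslant\ H^m\sum_{i\leqslant j}r_i\beta_i.\tag{1}$$
To see this, let $s$ be the rank of $S_j$, and write $\det S_j=\rho^*M\otimes\mathscr O_I(-b\eta)$. Over the open subset of $Y$ where $E$ is locally free, the inclusion of $S_j$ gives a nonzero map
$$M\longrightarrow\textstyle\bigwedge^sF^{e*}E\otimes\rho_*\mathscr O_I(b\eta).$$
Thus $b\geqslant0$, and there is a nonzero map from $M(-bH)$ to the reflexive exterior power of $F^{e*}E$. That sheaf is semistable, so
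$$M\cdot H^{m-1}-sq\,\mu(E)\leqslant bH^m.$$
Dividing by $q$ gives (1).

Both sides of (1) vanish for $j=t$. Multiply (1) by $\alpha_j-\alpha_{j+1}$ and sum over $j<t$. Summation by parts gives
$$\sum_ir_i\alpha_i^2\ \leqslant\ H^m\sum_ir_i\alpha_i\beta_i.\tag{2}$$

The slope on $I$ defined by $\eta^NH^{m-2}$ is the slope on the generic fiber of $I\to\mathbb P^N$. Each $Q_i$ is strongly semistable for this slope, and hence
$$\Delta(Q_i)\cdot\eta^{N-1}H^{m-2}\geqslant0.$$
On the other hand, additivity of the Chern character gives
$$\frac{q^2\Delta(E)}{r}=\sum_i\frac{\Delta(Q_i)}{r_i}-q^2\sum_ir_i(A_i-\beta_i\eta)^2.$$
Intersecting with $\eta^{N-1}H^{m-2}$ on $I$, we obtain
$$\frac{\Delta(E)\cdot H^{m-2}}{r}\ \geqslant\ 2a\sum_ir_i\alpha_i\beta_i-\sum_ir_i\,A_i^2\cdot H^{m-2}.$$
By the Hodge index theorem on $Y$, we have $A_i^2\cdot H^{m-2}\leqslant\alpha_i^2/H^m$. Together with (2), this shows that
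$$\frac{\Delta(E)\cdot H^{m-2}}{r}\ \geqslant\ \frac{2a-1}{H^m}\sum_ir_i\alpha_i^2.\qquad\square$$

COROLLARY 11. *Let $E$ be a vector bundle on $Y$ whose strong slopes are positive. Then $E$ is ample on some smooth connected complete intersection curve in $Y$.*

*Proof.* Suppose that $m\geqslant2$. Some Frobenius pullback of $E$ is a successive extension of strongly semistable sheaves of positive slope. By Proposition 10, their restrictions to $Y_a$ have positive strong slopes when $a$ is large. Restriction to $Y_a$ is exact, so the strong slopes of $E|_{Y_a}$ are positive.

Repeating this step, we obtain a smooth connected complete intersection curve $C$, defined over an algebraically closed extension of the base field, such that $E|_C$ has positive strong slopes. For large $e$, all Harder-Narasimhan slopes of $F^{e*}E|_C$ exceed $2g(C)$. By Serre duality, the twist of this bundle by $\mathscr O_C(-c)$ is globally generated for any point $c\in C$. Thus $F^{e*}E|_C$ is ample. Since Frobenius is finite and surjective, $E|_C$ is ample.

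Ampleness is open in families. Therefore a general complete intersection of the same multidegree over the original field has the same property. □

### 3.2 Proof of Theorem 4

Put $Y=X_{\overline K}$, and replace $H$ by a very ample multiple. By assumption, all Harder-Narasimhan slopes of $\Omega_Y$ are negative, so those of $T_Y$ are positive. By the theorem of Mehta and Ramanathan recalled above, the Harder-Narasimhan factors of $T_Y$ are strongly semistable. Hence the strong slopes of $T_Y$ are positive. Corollary 11 gives an ample curve on $Y$, and Theorem 3 gives a $K$-rational point of $X$. □

We finish by checking the two cases listed in the introduction. In case (i), the bundle $\Omega_Y$ is semistable of negative degree, so all its nonzero subsheaves have negative degree. In case (ii), a subsheaf of $\Omega_Y$ of rank $q$ and nonnegative degree would have determinant $\mathscr O_Y(jH)$ with $j\geqslant0$, and would give a nonzero section of $\Omega^q_Y(-jH)$.
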